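\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\A{\mathcal{A}}
\def\D{\mathcal{D}}
\def\L{\mathcal{L}}
\def\K{\mathcal{K}}
\def\h{\mathfrak{h}}
\def\sfc{\mathsf{c}}
\DeclareMathOperator{\tr}{tr}

\title{\bf Existence of the Active Phase of a Purely Coherent Quantum Contact Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the one-dimensional quantum contact process with the constraint of Rydberg facilitation: an atom is driven coherently when exactly one of its two neighbors is excited, and the only dissipation is spontaneous decay. This system has been predicted to undergo an absorbing-state phase transition. We prove that it does. When the drive is strong compared with the decay, a single excitation survives with positive probability, and there is a stationary state of positive density. This state tends to the infinite-temperature state as the ratio of drive to decay diverges.
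\end{abstract}

\section{Introduction}

The model can be pictured as a chain of two-level atoms, each either excited or at rest. An excited atom decays at rate $\gamma$. An atom with exactly one excited neighbor oscillates between its two levels, with a coupling $\Omega$. Excitations can therefore spread, as in the contact process of Harris \cite{harris}, and the configuration with no excitation is absorbing. The difference is that the spreading is generated by a Hamiltonian. It is reversible, and different ways of exciting the same atom may cancel each other.

The quantum contact process was introduced by Marcuzzi, Buchhold, Diehl and Lesanovsky \cite{mbdl} in two versions. In the first, the coupling is proportional to the number of excited neighbors. The second is the one above, which they derived from the physics of Rydberg atoms \cite[Section VII]{mbdl} and which is also called the QXP model \cite{bohm}. For both they predicted an \textit{active phase}, in which excitations persist forever, even when there is no incoherent branching. The evidence for this prediction comes from field theory \cite{mbdl} and from simulations of the first version \cite{carollo,gillman}. More recently Cho, Nancarrow, Tadi\'c and Xin \cite{cho} bounded the stationary states and the critical coupling of the first version by bootstrap methods. To our knowledge the existence of the active phase had not been proven for either version. The usual tools (a graphical construction, monotonicity, a dual process) are not available.

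Our main result (Theorem \ref{thm:main}) proves the prediction for the Rydberg version. We use no classical branching and no added dephasing, and the interaction is between nearest neighbors on $\Z$. The central point is that the edge of an active region has a positive drift, whatever the state in front of it. To see this we pass to an auxiliary system, the domain walls, which are free fermions when $\gamma=0$ \cite{ostmann}. The decay is neither quadratic nor local in these fermions. We show that, as $\Omega/\gamma\to\infty$, its non-quadratic part acts only where the local fermionic state is pure, and that the region where this state is mixed spreads linearly. A renormalization then carries this finite-time statement to all times.

Several ingredients have a history. The description of weakly damped integrable systems by a slowly varying generalized Gibbs ensemble comes from the physics literature \cite{lange}. The convergence of free fermions to quasi-free states under clustering assumptions goes back to \cite{lanford,haag}. We have no such assumption at our disposal, so we prove the form that we need. The argument excluding oscillations at intermediate scales is a div-curl argument \cite{tartar}, close to Zamolodchikov's factorization \cite{zamolodchikov}. The renormalization uses the idea of sparse faults, as in \cite{gacs,agp}.

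Here is the plan of the article. Section \ref{sec:model} contains the definitions and the main result. In Section \ref{sec:aux} we introduce the auxiliary fermions and list their basic properties. In Section \ref{sec:prelim} we study the states that are invariant under the Hamiltonian. These results are used in Section \ref{sec:kinetic} to derive a kinetic equation and to show that the active region spreads. The main result is proven in Section \ref{sec:proof}.

\section{Definition of the model and main result}
\label{sec:model}

Let $\A$ be the quasi-local algebra of a chain of qubits indexed by $\Z$, with Pauli matrices $X_k,Y_k,Z_k$, shift $\tau$ and tracial state $\tr$. We write $n_k=(1+Z_k)/2$ and $\sigma_k^\pm=(X_k\pm iY_k)/2$. The \textbf{constraint} at site $k$ is the projection
$$\Pi_k=n_{k-1}+n_{k+1}-2n_{k-1}n_{k+1}=\tfrac12(1-Z_{k-1}Z_{k+1}).$$
For $\Omega,\gamma>0$ the generator acts on local observables by $\L=\Omega\,\delta+\gamma\D$, where
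$$\delta A=i\sum_k[\Pi_kX_k,A],\qquad \D A=\sum_k\Big(\sigma_k^+A\sigma_k^--\tfrac12\{n_k,A\}\Big).$$
It defines a strongly continuous semigroup $(\Phi_t)_{t\ge0}$ of unital completely positive maps of $\A$ \cite{nvz}. A state $\omega$ evolves into $\omega_t=\omega\circ\Phi_t$.

For $\xi\subset\Z$ let $\omega^\xi$ be the product state whose excited sites are those of $\xi$. The \textbf{empty state} $\omega^\emptyset$ is stationary. The probability that the chain is empty at time $t$ is
$$e_t(\xi)=\lim_{L\to\infty}\omega^\xi_t\Big(\prod_{|k|\le L}(1-n_k)\Big).$$
It is non-decreasing in $t$, since $\omega^\emptyset$ is pure and stationary. We say that $\xi$ \textbf{survives} if $\lim_te_t(\xi)<1$.

\begin{theorem}\label{thm:main}
If $\Omega<\gamma/2$, then no finite set survives and every state converges to $\omega^\emptyset$. On the other hand there exists $\lambda_0<\infty$ such that the following holds whenever $\Omega/\gamma\ge\lambda_0$.
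\begin{enumerate}[(i)]
\item Every finite non-empty set survives.
\item There is a translation invariant stationary state $\nu_{\Omega/\gamma}$ with $\nu_{\Omega/\gamma}(n_0)>0$.
\item These states can be chosen so that $\nu_{\Omega/\gamma}(A)\to\tr(A)$ for every $A\in\A$ as $\Omega/\gamma\to\infty$. In particular their density tends to $1/2$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof gives no value for $\lambda_0$, and we do not show that there is a single critical point. It also does not cover the version in which $\Pi_k$ is replaced by $n_{k-1}+n_{k+1}$, because the domain walls are then no longer free.
\end{remark}

From now on we take $\gamma=1$, which is a choice of time unit. The letter $C$ denotes constants that may change from line to line and never depend on $\Omega$.

\section{The auxiliary fermions and their covariance}
\label{sec:aux}

\subsection{Domain walls}

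An observable is \textbf{even} or \textbf{odd} according to whether it is fixed or changes sign under the automorphism $(X_k,Y_k,Z_k)\mapsto(X_k,-Y_k,-Z_k)$. The Jordan--Wigner transformation identifies the algebra $\A_+$ of even observables with the even part of the algebra generated by anticommuting self-adjoint unitaries $u_b,w_b$, $b\in\Z$. Formally
$$u_b=\Big(\prod_{k<b}X_k\Big)Y_b,\qquad w_b=\Big(\prod_{k\le b}X_k\Big)Z_{b+1}.$$
We have $iu_bw_b=Z_bZ_{b+1}$ and $iw_bu_{b+1}=X_{b+1}$. Every other product of two distinct generators is, up to a phase, a string $B_kX_{k+1}\cdots X_{l-1}B'_l$ with $B,B'\in\{Y,Z\}$. We shall use the following description, valid for $f,g\in\{u,w\}$ and $y\ge1$, and also for $u_bw_b$.

\begin{quote}
$(\star)$ The string $f_bg_{b+y}$ has a letter $X$ or $Y$ at each of the sites $b+1,\dots,b+y$. It has a $Z$ at $b$ if $f=u$, a $Z$ at $b+y+1$ if $g=w$, and no other letter.
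\end{quote}

Define the \textbf{auxiliary fermions} by
$$\begin{pmatrix}a_b^1\\a_b^2\end{pmatrix}=\begin{pmatrix}0&-1\\1&0\end{pmatrix}^b\begin{pmatrix}u_b\\w_b\end{pmatrix}.$$
Then $ia_b^1a_b^2=Z_bZ_{b+1}$ and $\Pi_{b+1}X_{b+1}=\frac i2\sum_\sigma a_b^\sigma a_{b+1}^\sigma$. Consequently
\begin{equation}\label{eq:free}
\delta a_b^\sigma=a_{b+1}^\sigma-a_{b-1}^\sigma .
\end{equation}
Let $\theta$ be the automorphism $a_b^\sigma\mapsto a_{b+1}^\sigma$. It commutes with $\delta$, and $\theta^2=\tau^2$ on $\A_+$.

For $b,y\in\Z$ let $q_b(y)$ be the $2\times2$ matrix with entries $\frac i2[a_b^\sigma,a_{b+y}^{\sigma'}]$. We also write $q_b^\eta$ for these entries, with $\eta=(y,\sigma,\sigma')$. By \eqref{eq:free} they are conserved densities:
\begin{equation}\label{eq:current}
\delta q_b(y)=j_{b+1}(y)-j_b(y),\qquad j_b(y)=q_b(y-1)+q_{b-1}(y+1).
\end{equation}

\subsection{The covariance}

Let $\h$ be the space of square-summable sequences $(\Gamma(y))_{y\in\Z}$ of $2\times2$ matrices. With $\widehat\Gamma(p)=\sum_ye^{-ipy}\Gamma(y)$ and $|M|^2=\frac12\mathrm{Tr}\,M^*M$, its norm is
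$$\|\Gamma\|^2=\sum_y|\Gamma(y)|^2=\int|\widehat\Gamma(p)|^2\,dp .$$
Here and below $dp$ is the normalized measure on the circle, and $\langle\cdot,\cdot\rangle$ is the real part of the scalar product of $\h$. Functions of $p$ act on $\h$ by multiplying $\widehat\Gamma$. We define two more operators by
$$(V\Gamma)(y)=\Gamma(y-1)+\Gamma(y+1),\qquad(\sfc\Gamma)(y)=\Big(\frac{|y|}2+1+\mathbf 1_{y=0}\Big)\Gamma(y).$$
Thus $V$ is multiplication by $-v(p)$, where $v(p)=-2\cos p$. We write $\h^{1/2}$ for the form domain of $\sfc$.

For a $\tau^2$-invariant state $\omega$, let $\widetilde\omega=\frac12(\omega+\omega\circ\theta)$, a $\theta$-invariant state of $\A_+$. The \textbf{covariance} of $\omega$ is $\Gamma_\omega(y)=\widetilde\omega(q_0(y))$. In any state the real antisymmetric matrix of the expectations of $\frac i2[a_b^\sigma,a_{b'}^{\sigma'}]$ is a contraction. Hence $\widehat\Gamma_\omega(p)$ has operator norm at most $1$, and $\|\Gamma_\omega\|\le1$. We call $\Gamma_\omega$ \textbf{pure} if $\|\Gamma_\omega\|=1$, that is, if $\widehat\Gamma_\omega(p)$ is unitary for almost every $p$.

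A state is \textbf{steady} if it is invariant under $\tau^2$ and under the group $e^{t\delta}$. A steady state is \textbf{sharp} if, for every $\eta$,
$$\lim_{r\to\infty}\widetilde\omega\big((\bar q_r^{\,\eta}-\Gamma_\omega^\eta)^2\big)=0,\qquad\text{where }\ \bar q_r^{\,\eta}=\frac1{2r}\sum_{0\le b<2r}q_b^\eta .$$

\subsection{The action of the decay on the covariance}

\begin{lemma}\label{lem:decay}
Let $\omega$ be steady, with covariance $\Gamma$.
\begin{enumerate}[(i)]
\item $\omega(q_b(y))=\Gamma(y)$ for every $b$.
\item $\frac12\omega\big(\D q_0(y)+\D q_1(y)\big)=-(\sfc\Gamma)(y)+S_\omega(y)$, where the entries of $S_\omega$ are expectations of odd observables and $\|S_\omega\|\le C$.
\item Let $\Gamma_s$ be the covariance of $\omega\circ e^{s\D}$. If $\Gamma\in\h^{1/2}$, then for every $\Gamma'\in\h^{1/2}$
$$\lim_{s\downarrow0}s^{-1}\langle\Gamma',\Gamma_s-\Gamma\rangle=\langle\Gamma',S_\omega-\sfc\Gamma\rangle .$$
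\end{enumerate}
\end{lemma}

\begin{proof}
Write $\omega(q_b(y))=\Gamma(y)+(-1)^bd(y)$, with $d\in\h$. By \eqref{eq:current}, $\omega(j_b(y))$ does not depend on $b$. So $d(y-1)=d(y+1)$ for all $y$, and $d=0$.

On one site we have $\D X=-X/2$, $\D Y=-Y/2$ and $\D Z=-Z-1$. Thus if $P$ is a string as in $(\star)$ with $z$ letters $Z$, then $\D P$ equals $-(y/2+z)P$ minus the sum of the strings obtained by deleting one $Z$. The latter are odd. Changing $b$ into $b+1$ in $q_b^\eta$ exchanges $u$ and $w$ in both factors. So the mean of $z$ over $b\in\{0,1\}$ is $1$ when $y\ne0$, while $z=2$ for the non-zero entries with $y=0$. This gives the formula in (ii).

Deleting a $Z$ on the left at site $b$ gives the strings $X_{b+1}\cdots X_{l-1}B_l$, with $l>b$ and $B\in\{Y,Z\}$. For fixed $b$ these anticommute pairwise, so the squares of their expectations sum to at most $1$. The same is true for deletions on the right at a fixed site. By $\tau^2$-invariance, $\|S_\omega\|\le C$.

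Finally $e^{s\D}$ multiplies $X$ and $Y$ by $e^{-s/2}$ and sends $Z$ to $e^{-s}Z-(1-e^{-s})$. Hence
$$\Gamma_s(y)=e^{-s|y|/2}\Big(\Gamma(y)-s(1+\mathbf 1_{y=0})\Gamma(y)+sS_\omega(y)+O(s^2)\Big),$$
uniformly in $y$. The error term has norm $O(s^{3/2})$ in $\h$, and (iii) follows by dominated convergence.
\end{proof}

\section{Preliminary results}
\label{sec:prelim}

In this section we describe the source term $S_\omega$. It vanishes when the covariance of a sharp state is not pure (Proposition \ref{prop:noorder}), and we have a sign condition when the covariance is pure (Proposition \ref{prop:pure}).

For $f\in\ell^2(\Z;\mathbb C^2)$ let $a(f)=\sum f_b^\sigma a_b^\sigma$. Then $\{a(f)^*,a(g)\}=2(f,g)$ and $\|a(f)\|\le\sqrt2\|f\|$. By \eqref{eq:free}, $\theta^xe^{t\delta}$ sends $a(f)$ to $a(f^{x,t})$, where
$$\widehat{f^{x,t}}(p)=e^{-i(xp+2t\sin p)}\widehat f(p).$$
We extend $\widetilde\omega$ to the whole fermion algebra by setting it to zero on products of an odd number of fermions. We take $p\in[-\pi,\pi]$, so that $v(p)$ is a strictly increasing function of $|p|$.

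\begin{lemma}\label{lem:single}
Let $\omega$ be steady and let $I\subset[0,\pi]$ be an interval. Suppose that $\widehat f_1$ vanishes for $|p|\notin I$ and that $\widehat f_2,\dots,\widehat f_{2n}$ vanish for $|p|\in I$. Then $\widetilde\omega(a(f_1)\cdots a(f_{2n}))=0$.
\end{lemma}

\begin{proof}
By continuity we may assume that the $\widehat f_i$ are smooth, and that there is a compact interval $U$ which contains $v(\mathrm{supp}\,\widehat f_1)$ in its interior and is disjoint from $v(\mathrm{supp}\,\widehat f_i)$ for $i\ge2$. Let $R_{x,t}=a(f_2^{x,t})\cdots a(f_{2n}^{x,t})$ and $\psi_t(x)=\widetilde\omega(a(f_1)R_{x,t})$.

The functional $h\mapsto\widetilde\omega(a(h)R_{0,0})$ is bounded on $\ell^2$. By invariance of $\widetilde\omega$,
$$\psi_t(x)=\widetilde\omega\big(a(f_1^{-x,-t})R_{0,0}\big)=\int e^{i(xp+2t\sin p)}F(p)\,dp$$
for some $F\in L^2$ supported in $\mathrm{supp}\,\widehat f_1$. Approximating $F$ by smooth functions and using non-stationary phase, we get
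\begin{equation}\label{eq:mass}
\sum_{x\in tU}|\psi_t(x)|^2\underset{t\to\infty}{\longrightarrow}\|F\|_2^2 .
\end{equation}

Fix a large $\varrho$ and let $\mathcal I=\{(x,t):t\in\{\varrho,\varrho^2,\dots\},\ x\in tU\cap\Z\}$. For two points of $\mathcal I$ we have
$$\|\{R_{x,t}^*,R_{x',t'}\}\|\le C\sum_{i,k\ge2}|(f_i^{x,t},f_k^{x',t'})| .$$
If $t=t'$ this is at most $C(1+|x-x'|)^{-2}$. If $t>t'$, then $(x-x')/(t-t')$ is within $|U|/(\varrho-1)$ of $U$. For large $\varrho$, non-stationary phase then gives the bound $Ct^{-3}$. So these norms form a matrix with bounded row sums.

It follows that every finite sum $B=\sum_{\mathcal I}c_{x,t}R_{x,t}$ satisfies $\|B\|^2\le\|\{B^*,B\}\|\le C\sum|c_{x,t}|^2$. Applying this to $\widetilde\omega(a(f_1)B)$ gives $\sum_{\mathcal I}|\psi_t(x)|^2<\infty$. By \eqref{eq:mass}, $F=0$, and so $\psi_0(0)=0$.
\end{proof}

\begin{lemma}\label{lem:wick}
If $\omega$ is steady and sharp, then $\widetilde\omega$ satisfies Wick's formula.
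\end{lemma}

\begin{proof}
Let $f_1,\dots,f_{2n}$ be finitely supported. Cut $[0,\pi]$ into $L$ equal closed intervals $I_1,\dots,I_L$, and define $f_{i,l}$ by restricting $\widehat f_i$ to $|p|\in I_l$. Then $\|f_{i,l}\|\le CL^{-1/2}$, and fermions with different values of $l$ anticommute.

Expand $\widetilde\omega(a(f_1)\cdots a(f_{2n}))$ as a sum over $(l_1,\dots,l_{2n})$. Each term is $O(L^{-n})$. A term in which some value appears exactly once vanishes by Lemma \ref{lem:single}. Among the other terms, only $O(L^{n-1})$ have fewer than $n$ distinct values. Therefore
\begin{equation}\label{eq:pairings}
\widetilde\omega(a(f_1)\cdots a(f_{2n}))=\sum_{\text{pairings }\pi}\mathrm{sgn}(\pi)\,\widetilde\omega\Big(\prod_{(i,k)\in\pi}W_{ik}\Big)+O(1/L),
\end{equation}
where $W_{ik}=\sum_la(f_{i,l})a(f_{k,l})$. These operators are bounded uniformly in $L$, and $\widetilde\omega(W_{ik})=\widetilde\omega(a(f_i)a(f_k))$ by $\theta$-invariance. So it suffices to show that their variances tend to $0$.

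Work in the GNS representation of $\widetilde\omega$, with cyclic vector $\Psi$ and with the unitary group implementing $\theta^xe^{t\delta}$. Let $E_0$ project on the $\theta$-invariant vectors. By sharpness, the mean ergodic theorem and continuity, $E_0a(f)a(g)\Psi=\widetilde\omega(a(f)a(g))\Psi$ for all $f$ and $g$. Thus
$$(W_{ik}-\widetilde\omega(W_{ik}))\Psi=\sum_l\Psi_l,\qquad\Psi_l=(1-E_0)a(f_{i,l})a(f_{k,l})\Psi .$$
The spectral measure of $\Psi_l$ is carried by the points $(p+p',2\sin p+2\sin p')$ with $|p|,|p'|\in I_l$ and $p+p'\ne0$ modulo $2\pi$. Such a point determines the unordered pair $\{p,p'\}$, because $\sin p+\sin p'=2\sin\frac{p+p'}2\cos\frac{p-p'}2$. Hence $\Psi_l\perp\Psi_{l'}$ when $|l-l'|\ge2$. As $\|\Psi_l\|\le C/L$, we get $\|\sum_l\Psi_l\|^2\le C/L$. We conclude by letting $L\to\infty$ in \eqref{eq:pairings}.
\end{proof}

\begin{proposition}\label{prop:noorder}
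Let $\omega$ be steady and sharp. If $\|\Gamma_\omega\|<1$, then $\omega$ vanishes on odd observables, and in particular $S_\omega=0$. If $\Gamma_\omega=0$, then $\omega=\tr$.
\end{proposition}

\begin{proof}
Let $O\neq1$ be a Pauli string and $\bar O_r=r^{-1}\sum_{0\le k<r}\tau^{2k}O$. The observable $\bar O_r^2$ is even and positive, so
\begin{equation}\label{eq:cs}
|\omega(O)|^2\le\omega(\bar O_r^2)\le2\widetilde\omega(\bar O_r^2).
\end{equation}
Suppose $O$ is odd. Up to a phase, $O\,\tau^{2k}O$ is a product of an even number of distinct fermions. It contains $a_b^1$ and $a_b^2$ for all but a bounded number of the $b$ lying between the two supports, since it anticommutes with them. By Lemma \ref{lem:wick} its expectation is, in modulus, the Pfaffian of a submatrix of the covariance matrix.

The rows of the full matrix have norm $r_1$ or $r_2$, according to the value of $\sigma$. Here $r_1,r_2\le1$ and $r_1^2+r_2^2=2\|\Gamma_\omega\|^2<2$. Hadamard's inequality shows that $\widetilde\omega(O\,\tau^{2k}O)\to0$ as $k\to\infty$, and \eqref{eq:cs} gives $\omega(O)=0$.

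If $\Gamma_\omega=0$, then $\widetilde\omega=\tr$ on $\A_+$ by Lemma \ref{lem:wick}. Then \eqref{eq:cs} gives $\omega(O)=0$ for every string $O\ne1$.
\end{proof}

\begin{proposition}\label{prop:pure}
Let $\omega$ be steady, with a pure covariance $\Gamma\in\h^{1/2}$. For every smooth function $\zeta(p)\ge0$,
$$\langle\zeta\Gamma,S_\omega-\sfc\Gamma\rangle\le0 .$$
If equality holds for $\zeta=1$, then $\omega(Z_0Z_1)=1$.
\end{proposition}

\begin{proof}
Since $|\widehat\Gamma_s|\le1=|\widehat\Gamma|$ almost everywhere, $\langle\zeta\Gamma,\Gamma_s-\Gamma\rangle\le0$. The inequality follows from Lemma \ref{lem:decay}(iii).

Assume now equality for $\zeta=1$, so that $\langle\Gamma,\Gamma_s\rangle=1-o(s)$. For a state $\omega'$, let $K'$ be the matrix of the $\omega'(\frac i2[a_\alpha,a_\beta])$, where $\alpha$ and $\beta$ range over the pairs $(b,\sigma)$. Then $\omega'(a(f)^*a(f))=(f,(1-iK')f)$. Let $K$ be this matrix for $\omega$. By purity and Lemma \ref{lem:decay}(i), $P=(1+iK)/2$ is a projection. Put $B_\alpha=a(Pe_\alpha)^*a(Pe_\alpha)$, where $(e_\alpha)$ is the canonical basis.

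By cyclicity of the trace per site, the mean of $\omega(e^{s\D}B_\alpha)$ over the four $\alpha$ with $b\in\{0,1\}$ equals $\frac12(1-\langle\Gamma,\Gamma_s\rangle)$. By positivity and $\tau^2$-invariance, $\omega(e^{s\D}B_\alpha)=o(s)$ for every $\alpha$. On the other hand, keeping only the Kraus operator that describes a decay at site $k$, we have
$$e^{s\D}B_\alpha\ge(1-e^{-s})\,\sigma_k^+\big(e^{s\D^{(k)}}B_\alpha\big)\sigma_k^-,$$
where $\D^{(k)}$ is the decay at all other sites. Letting $s\to0$ gives $\omega(\sigma_k^+B_\alpha\sigma_k^-)=0$ for all $k$ and $\alpha$.

Suppose $\omega(n_k)>0$ and let $\omega'=\omega(\sigma_k^+\cdot\sigma_k^-)/\omega(n_k)$. We have just shown that $P(1-iK')P=0$. Since $1-iK'\ge0$, this gives $iK'P=P$. The complex conjugate of $P$ is $1-P$, so $K'=K$.

In the state $\omega'$ site $k$ is at rest, so every string with an $X$ or a $Y$ at $k$ has zero expectation. If $\omega(n_k)=0$, the same is true of $\omega$ itself. By $(\star)$, in both cases $K$ vanishes on all products of two fermions that have an $X$ or a $Y$ at $k$. As $k$ is arbitrary, $\Gamma(y)=0$ for $y\ne0$. Purity then forces $\omega(Z_bZ_{b+1})=\pm1$, with the same sign for all $b$.

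If the sign were negative, we could choose $k$ with $\omega(n_k)>0$. The corresponding $\omega'$ would satisfy $\omega'(Z_kZ_{k+1})=1$, which contradicts $K'=K$.
\end{proof}

\section{Kinetic estimates}
\label{sec:kinetic}

\subsection{The limit of strong drive}

Let $N=\lfloor\Omega\rfloor$. We measure distances in units of $N$. For a local observable $A$ and $\varphi\in C_c^\infty(\R)$, set
$$[A,\varphi]_N=\frac2N\sum_k\varphi(2k/N)\,\tau^{2k}A,\qquad Q^\eta(\varphi)=\frac1N\sum_b\varphi(b/N)\,q_b^\eta .$$
These observables are bounded uniformly in $N$, and their commutators are $O(1/N)$. Moreover $Q^\eta(\varphi)=[\frac12(q_0^\eta+q_1^\eta),\varphi]_N+O(1/N)$.

Let $\K$ be the set of measurable maps $\Gamma:\R\to\h$ such that $\widehat\Gamma(x,p)$ has operator norm at most $1$ almost everywhere. With the weak-$*$ topology it is compact and metrizable. We call a continuous path $\Gamma:[0,T]\to\K$ \textbf{admissible} if there is a measurable family of states $(\omega_{t,x})$ with the following two properties. For almost every $(t,x)$, the state $\omega_{t,x}$ is steady and sharp and has covariance $\Gamma(t,x)$. And for each $y$, in the sense of distributions,
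\begin{equation}\label{eq:kinetic}
\partial_t\Gamma=V\partial_x\Gamma-\sfc\Gamma+S,\qquad S(t,x)=S_{\omega_{t,x}} .
\end{equation}

We use the superposition principle of Ambrosio and Trevisan \cite[Theorem 7.1]{at}, in the following form. Let $(P_t)_{t\in[0,T]}$ be a weakly continuous family of probability measures on $\R^{\mathbb N}$. Let $b=(b_i)$ be a time-dependent Borel vector field, each component of which is bounded. Suppose that $\frac d{dt}\int F\,dP_t=\int\sum_ib_i\,\partial_iF\,dP_t$ in the sense of distributions, for all smooth cylindrical $F$. Then there is a random integral curve of $b$ whose law at each time $t$ is $P_t$.

\begin{proposition}\label{prop:limit}
Fix $T>0$. Let $\Omega\to\infty$ along a sequence, and for each $\Omega$ let $\omega$ be an arbitrary initial state. Along a subsequence there is a random admissible path such that the following holds.
\begin{enumerate}[(i)]
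\item For every polynomial $F$ in finitely many of the $Q^\eta(\varphi)$, uniformly in $t\in[0,T]$, $\omega_t(F)$ converges to the expectation of the same polynomial in the variables $\int\varphi(x)\Gamma^\eta(t,x)\,dx$.
\item For every local $A$ and every $\varphi$,
$$\int_0^T\omega_t([A,\varphi]_N)\,dt\longrightarrow\E\int_0^T\!\!\int\varphi(x)\,\omega_{t,x}(A)\,dx\,dt .$$
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: the limit measures.} The sequences $([A,\varphi]_N)$ generate a separable commutative $C^*$-algebra in the quotient of the bounded sequences by the null sequences. A character of this algebra is bilinear in $(A,\varphi)$, non-negative for $A,\varphi\ge0$, unchanged by $A\mapsto\tau^2A$, and equal to $\int\varphi$ for $A=1$. By the Radon--Nikodym theorem it has the form $\int\varphi(x)\varpi_x(A)\,dx$, for a measurable field $\varpi$ of $\tau^2$-invariant states.

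So along a subsequence there is a random pair $(t,\varpi)$, with $t$ uniform on $[0,T]$, which describes the limits of all time averages. That is, for every continuous $g$ and every polynomial $F$ in the $[A,\varphi]_N$,
$$\frac1T\int_0^Tg(t)\,\omega_t(F)\,dt\longrightarrow\E[g(t)F(\varpi)] .$$
Let $\Gamma(x)$ be the covariance of $\varpi_x$, and let $\omega_{t,\Gamma,x}$ be a jointly measurable version of $\E[\varpi_x\mid t,\Gamma]$. This is a $\tau^2$-invariant state with covariance $\Gamma(x)$.

By \eqref{eq:current} and a summation by parts,
\begin{equation}\label{eq:LQ}
\L Q^\eta(\varphi)=-(VQ)^\eta(\varphi')+\big[\tfrac12\D(q_0^\eta+q_1^\eta),\varphi\big]_N+O(1/N).
\end{equation}
The map $\delta$ is a derivation. On products of the observables considered here, $\D$ obeys the Leibniz rule up to $O(1/N)$. Hence $t\mapsto\omega_t(F)$ is Lipschitz, uniformly in $\Omega$, when $F$ is a polynomial in the $Q^\eta(\varphi)$. Along a further subsequence these functions converge uniformly. Their limits are the moments of a weakly continuous family $(P_t)$ of laws on $\K$, and $P_t$ is the conditional law of $\Gamma$ given $t$.

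\medskip
\textit{Step 2: the states $\omega_{t,\Gamma,x}$ are steady.} For such a polynomial $F$,
$$\L(F\,[A,\varphi]_N)=\Omega\,F\,[\delta A,\varphi]_N+O(1).$$
Take expectations, integrate against a smooth $g(t)$ and divide by $\Omega$. In the limit we find $\E[g(t)F(\Gamma)\int\varphi\,\varpi_x(\delta A)\,dx]=0$. So, almost everywhere, $\omega_{t,\Gamma,x}(\delta A)=0$ for all local $A$. The local observables are a core for $\delta$, which proves the claim.

\medskip
\textit{Step 3: they are sharp.} The shift $\theta$ is asymptotically abelian on $\A_+$. Decompose $\widetilde\omega_{t,\Gamma,x}$ into $\theta$-ergodic states \cite[Section 4.3]{br}. This gives
$$\lim_r\widetilde\omega_{t,\Gamma,x}(q_0^\eta\,\bar q_r^{\,\eta'})=\lim_r\widetilde\omega_{t,\Gamma,x}(\bar q_r^{\,\eta}\bar q_r^{\,\eta'})=\Gamma^\eta(x)\Gamma^{\eta'}(x)+\Sigma^{\eta\eta'}_{t,\Gamma,x},$$
where $\Sigma$ is the covariance matrix of a random vector in the unit ball of $\h$. In particular $\Sigma\ge0$ and its trace is at most $2$. Fix $\varphi\ge0$ and let $\overline\Sigma=\E\int\varphi(x)\Sigma_{t,\Gamma,x}\,dx$. It suffices to prove that $\overline\Sigma$ commutes with $V$. Indeed $\overline\Sigma$ is compact and $V$ has no eigenvalue, so this forces $\overline\Sigma=0$.

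Let $\kappa_r$ be the uniform law on $\{0,\dots,2r-1\}$. Let $\rho$ be a smooth probability density with compact support, and let $\kappa_\epsilon'$ be the law on $\Z$ proportional to $\rho(z/\epsilon N)$. Define a finitely supported function $\chi$ by $\chi(z+1)-\chi(z)=\kappa_r(z)-\kappa'_\epsilon(z)$. For large $N$ we have $\sum_z|\chi(z)|\le C\epsilon N$. Put
$$B=\frac1N\sum_{b,z}\varphi(b/N)\,\chi(z)\,q_b^\eta q_{b+z}^{\eta'} .$$
Then $\|B\|+\|\D B\|\le C\epsilon N$. Integrating $\frac d{dt}\omega_t(B)=\Omega\,\omega_t(\delta B)+\omega_t(\D B)$ gives
$$\Big|\int_0^T\omega_t(\delta B)\,dt\Big|\le C\epsilon .$$
Two summations by parts in \eqref{eq:current} give
$$\delta B=\frac1N\sum_{b,z}\varphi(b/N)\big(\kappa_r(z)-\kappa'_\epsilon(z)\big)\big(j_b^\eta q_{b+z}^{\eta'}-q_b^\eta j_{b+z+1}^{\eta'}\big)+O(\epsilon).$$
We take time averages and treat the two kernels separately. Let $M=\E\int\varphi(x)\,\Gamma(x)\otimes\Gamma(x)\,dx$.

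The part with $\kappa_r$ is of the form $[A,\varphi]_N+O(1/N)$. Letting $\Omega\to\infty$ and then $r\to\infty$, it tends to the $(\eta,\eta')$ entry of the commutator $[V,M+\overline\Sigma]$.

In the part with $\kappa'_\epsilon$, the kernel $\varphi(x)\epsilon^{-1}\rho((x'-x)/\epsilon)$ can be uniformly approximated by finite sums of products. So as $\Omega\to\infty$ this part tends to
$$\E\iint\varphi(x)\,\epsilon^{-1}\rho\Big(\frac{x'-x}\epsilon\Big)\Big((V\Gamma)^\eta(x)\Gamma^{\eta'}(x')-\Gamma^\eta(x)(V\Gamma)^{\eta'}(x')\Big)dx\,dx' .$$
As $\epsilon\to0$ this tends to the same entry of $[V,M]$. Hence $[V,\overline\Sigma]=0$.

\medskip
\textit{Step 4: paths.} Embed $\K$ in $\R^{\mathbb N}$ by the coordinates $\int\varphi\Gamma^\eta$, with $\varphi$ in a countable dense set of test functions. By \eqref{eq:LQ}, Step 2 and Lemma \ref{lem:decay}(ii), the family $(P_t)$ solves the continuity equation for the vector field with components
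$$\int\Big(-\varphi'\,(V\Gamma)^\eta+\varphi\,\big(S_{\omega_{t,\Gamma,x}}-\sfc\Gamma\big)^\eta\Big)dx .$$
This holds first for polynomials $F$, and then for smooth cylindrical $F$ because the coordinates are bounded. The superposition principle provides a random path with marginals $P_t$ that solves \eqref{eq:kinetic} with $\omega_{t,x}=\omega_{t,\Gamma(t),x}$. By Steps 2 and 3 and Fubini's theorem, it is almost surely admissible. Both (i) and (ii) hold by construction.
\end{proof}

\subsection{Spreading of the active region}

The rest of this section is deterministic. For an admissible path we write
$$\mu(t,x,p)=1-|\widehat\Gamma(t,x,p)|^2\in[0,1],\qquad\bar\mu(t,x)=\int\mu\,dp=1-\|\Gamma(t,x)\|^2 .$$
Let $\mathcal G$ be the operator on the circle with Fourier multiplier $-(|y|/2+\mathbf 1_{y\ne0})$. It generates a Cauchy process whose position is in addition resampled uniformly at rate $1$.

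\begin{lemma}\label{lem:energy}
An admissible path belongs to $L^2_{loc}((0,T)\times\R;\h^{1/2})$. For every smooth real $\zeta(t,x,p)$ with compact support in $0<t<T$,
\begin{equation}\label{eq:energy}
\iiint\mu\,(\partial_t+v\partial_x)\zeta=2\iint\langle\zeta\Gamma,S-\sfc\Gamma\rangle .
\end{equation}
If $\zeta\ge0$, then
\begin{equation}\label{eq:super}
\iiint\mu\,(\partial_t+v\partial_x+\mathcal G)\zeta\le0 .
\end{equation}
\end{lemma}

\begin{proof}
Mollify $\Gamma$ and $S$ in $(t,x)$. The mollified functions $\Gamma^\epsilon$ and $S^\epsilon$ are smooth with values in $\h$ and satisfy \eqref{eq:kinetic}, so $\sfc\Gamma^\epsilon\in\h$. Taking the scalar product with $\zeta\Gamma^\epsilon$ gives \eqref{eq:energy} for them. With $\zeta\ge0$ independent of $p$, this bounds $\iint\zeta\langle\Gamma^\epsilon,\sfc\Gamma^\epsilon\rangle$ uniformly in $\epsilon$. Hence $\Gamma\in L^2_{loc}(\h^{1/2})$, and $\Gamma^\epsilon\to\Gamma$ in that space. Smooth functions of $p$ act boundedly on $\h^{1/2}$, so \eqref{eq:energy} passes to the limit.

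For \eqref{eq:super} it is enough to check that, for almost every $(t,x)$,
\begin{equation}\label{eq:pointwise}
2\langle\zeta\Gamma,S-\sfc\Gamma\rangle\le-\int\mu\,\mathcal G\zeta\,dp .
\end{equation}
Where $\bar\mu=0$ the right-hand side vanishes, and this is Proposition \ref{prop:pure}.

Where $\bar\mu>0$ we have $S=0$ by Proposition \ref{prop:noorder}. Let $\Lambda$ be the multiplier $|y|/2$, so that $\sfc\Gamma$ has Fourier transform $\Lambda\widehat\Gamma+\widehat\Gamma+\Gamma(0)$. As $e^{-s\Lambda}$ is a Markov semigroup, Jensen's inequality gives
$$2\langle\zeta\Gamma,\Lambda\Gamma\rangle\ge\int|\widehat\Gamma|^2\Lambda\zeta\,dp ,$$
first for smooth $\widehat\Gamma$ (see \cite{cordoba}) and then on $\h^{1/2}$ by density. Also, for each $p$, with the dot denoting the real scalar product associated with $|\cdot|$,
$$2\widehat\Gamma\cdot(\widehat\Gamma+\Gamma(0))\ge|\widehat\Gamma|^2-|\Gamma(0)|^2\ge|\widehat\Gamma|^2-\|\Gamma\|^2 .$$
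Adding these, $2\langle\zeta\Gamma,\sfc\Gamma\rangle\ge-\int|\widehat\Gamma|^2\mathcal G\zeta\,dp=\int\mu\,\mathcal G\zeta\,dp$, which is \eqref{eq:pointwise}.
\end{proof}

Let $m(t,x)$ be the entry of $\Gamma(t,x)$ with $\eta=(0,1,2)$. It is the local mean of $Z_bZ_{b+1}$, it equals $1$ in the empty state, and $|m|\le\|\Gamma\|$.

\begin{proposition}\label{prop:spread}
If an admissible path satisfies $\int_0^1m(0,x)\,dx<1$, then for $16<t<T$
$$\int_{-2}^2\|\Gamma(t,x)\|^2\,dx\le(4+t)\,e^{-t/2}.$$
\end{proposition}

\begin{proof}
First, $\mu$ does not vanish almost everywhere on $0<t<1$, $0<x<1$. Otherwise \eqref{eq:energy} would give $\langle\Gamma,S-\sfc\Gamma\rangle=0$ almost everywhere on this square. Proposition \ref{prop:pure} would give $m=1$ there, and by continuity in $t$ this contradicts the hypothesis.

Next let $(p_s)$ be the process with generator $\mathcal G$ started at any $p$, and let $x_s=\int_0^sv(p_r)\,dr$. We claim that $x_s$ belongs with positive probability to any subset of $(-s,s)$ of positive Lebesgue measure. Consider the event that there is exactly one resampling before time $s$, at a time $r_0\le s/10$, and that the Cauchy part $(c_r)$ stays within $0.4$ of $0$ up to time $s$. This event has positive probability. On it, given $r_0$ and $(c_r)$,
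$$x_s=x_{r_0}-2\,\mathrm{Re}\Big(e^{iU}\int_{r_0}^se^{ic_r}dr\Big),$$
with $U$ uniform on the circle. Here $|x_{r_0}|\le0.2s$ and the integral has modulus at least $0.8s$. So the conditional law of $x_s$ has a positive density on $(-s,s)$, as claimed.

For $0\le\psi\in C_c^\infty((0,T)\times\R)$ put
$$h(t,x,p)=\E_p\int_0^\infty\psi(t+s,x+x_s)\,ds .$$
This function is smooth, it vanishes for $t$ near $T$ and for large $|x|$, and $(\partial_t+v\partial_x+\mathcal G)h=-\psi$. Let $g$ be smooth and non-decreasing, equal to $0$ near $t=0$ and to $1$ for $t\ge1$. Taking $\zeta=g(t)h$ in \eqref{eq:super} gives
$$\iint\bar\mu\,\psi\ge\iiint g'(t)\,\mu\,h .$$
Both sides are integrals of $\psi$ against locally finite measures, so the inequality extends to indicator functions. Choose $g$ so that $g'\mu$ has positive integral over the square above. By the claim, the right-hand side is then positive for the indicator of any subset of positive measure of
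$$\mathcal W=\{(t,x):\ t<T,\ |x|<t-2\}.$$
Therefore $\bar\mu>0$ almost everywhere in $\mathcal W$. By Proposition \ref{prop:noorder}, $S=0$ there.

Since $\sfc\ge1$, equation \eqref{eq:energy} now gives, in $\mathcal W$,
$$\partial_t\|\Gamma\|^2+\partial_xJ\le-2\|\Gamma\|^2,\qquad J=\int v\,|\widehat\Gamma|^2dp,\qquad|J|\le2\|\Gamma\|^2 .$$
For $t>16$ the trapezoid $\{(s,x):3t/4\le s\le t,\ |x|\le2+2(t-s)\}$ lies in $\mathcal W$. The flux through its sides has a favorable sign, and its base has length $4+t$. Integrating over it gives the stated bound for almost every $t$. The bound extends to every $t$ by weak continuity of the path and lower semicontinuity of the norm.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

In Section \ref{subsec:blocks} we turn Proposition \ref{prop:spread} into an estimate for blocks of length $N$. In Section \ref{subsec:renorm} we extend it to all larger scales. Section \ref{subsec:final} contains the proof of Theorem \ref{thm:main} itself.

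\subsection{Good blocks}
\label{subsec:blocks}

For $x\in\Z$ let $M_x=N^{-1}\sum_{xN\le b<(x+1)N}Z_bZ_{b+1}$. We say that the $0$-block $x$ is \textbf{good} if $M_x\le1/2$, and we write $G_{0,x}$ for the corresponding projection. Set
$$\varepsilon_0=\sup_{20\le t\le40}\big\|G_{0,0}\,\Phi_t(1-G_{0,-1}G_{0,0}G_{0,1})\,G_{0,0}\big\| .$$

\begin{lemma}\label{lem:base}
$\varepsilon_0\to0$ as $\Omega\to\infty$.
\end{lemma}

\begin{proof}
If not, there are $\Omega\to\infty$, states $\omega$ with $\omega(G_{0,0})=1$, times $t_\Omega\to t\in[20,40]$ and $x\in\{-1,0,1\}$ such that $\omega_{t_\Omega}(1-G_{0,x})$ stays away from $0$. Apply Proposition \ref{prop:limit} with $T=41$. Approximating the indicator of $[x,x+1]$ by smooth functions, we see that the law of $M_x$ in the state $\omega_{t_\Omega}$ converges to that of $\int_x^{x+1}m(t,\cdot)$, and similarly at time $0$. So $\int_0^1m(0,\cdot)\le1/2$ almost surely. By Proposition \ref{prop:spread},
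$$\Big|\int_x^{x+1}m(t,\cdot)\Big|\le(24e^{-10})^{1/2}<\frac12$$
almost surely, which is a contradiction.
\end{proof}

\subsection{Renormalization}
\label{subsec:renorm}

We need the quasi-locality of the dynamics \cite{nvz,bk}. For $\Lambda\subset\Z$, let $\Phi^\Lambda_t$ be generated by the terms of $\L$ supported in $\Lambda$. There are absolute constants $c_0$ and $C$ with the following property. If $\Omega\ge1$, if $A$ is supported in a finite set $\Lambda_0$, and if $\Lambda$ contains the $r$-neighborhood of $\Lambda_0$, then
\begin{equation}\label{eq:LR}
\|\Phi_tA-\Phi_t^\Lambda A\|\le C\,|\Lambda_0|\,\|A\|\,e^{c_0\Omega t-r}.
\end{equation}

Fix an integer $D$ with $(D-4)/2\ge160c_0+1$, and let $L\ge10D$ be an integer. Define
$$L_k=L(k+1)^2,\qquad\ell_0=N,\quad\ell_{k+1}=L_k\ell_k,\qquad T_0=20,\quad T_{k+1}=(L_k+3D)\,T_k .$$
Since $\prod_k(1+3D/L_k)\le2$, we have $T_k\le40\ell_k/N$.

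The $(k+1)$-block $x$ consists of the $k$-blocks $xL_k,\dots,(x+1)L_k-1$. It is good if at most $D$ of them are not good. Let $G_{k,x}$ be the projection on the event that the $k$-block $x$ is good. These projections are diagonal in the configuration basis, and $G_{k,x}$ is supported in $[x\ell_k,(x+1)\ell_k]$. Put
$$B_{k,x}=1-G_{k,x-1}G_{k,x}G_{k,x+1},\qquad\varepsilon_k=\sup_{T_k\le t\le2T_k}\|G_{k,0}\,\Phi_t(B_{k,0})\,G_{k,0}\| .$$

\begin{proposition}\label{prop:renorm}
For every $L\ge10D$ and $\beta>0$, if $\Omega$ is large enough then $\varepsilon_k\le\exp(-\beta2^k)$ for all $k\ge0$.
\end{proposition}

\begin{proof}
Fix $k$ and $t\in[T_{k+1},2T_{k+1}]$. Let $n=L_k+3D$ and $s=t/n\in[T_k,2T_k]$. For $\xi\subset[-L_k-1,2L_k]\cap\Z$, let $P_\xi$ project on the event that $\xi$ is the set of good $k$-blocks in this range. These are $d=2^{3L_k+2}$ orthogonal projections with sum $1$.

Every $A\ge0$ satisfies $A\le d\sum_\xi P_\xi AP_\xi$. Using this at each of the times $0,s,\dots,ns$, together with the positivity of $\Phi_s$, we get
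\begin{equation}\label{eq:histories}
\|G_{k+1,0}\,\Phi_t(B_{k+1,0})\,G_{k+1,0}\|\le d^{\,n+1}\sum_{\xi_0,\dots,\xi_n}\ \prod_{i<n}\|P_{\xi_i}\Phi_s(P_{\xi_{i+1}})P_{\xi_i}\| .
\end{equation}
The sum is over the sequences such that the $(k+1)$-block $0$ is good in $\xi_0$, while one of the $(k+1)$-blocks $-1,0,1$ is not good in $\xi_n$.

For $x\in[-L_k,2L_k)$, call $(x,i)$ a \textbf{fault} if $x\in\xi_i$ and $\{x-1,x,x+1\}\not\subset\xi_{i+1}$. We claim that every sequence in the sum has two faults $(x,i)$ and $(x',i')$ with $i\ne i'$ or $|x-x'|\ge D$.

Suppose not. Then all faults lie in $I\times\{i_0\}$, for some $i_0$ and some interval $I$ of $D$ integers. Let $z\in[-L_k,2L_k)\setminus I$. The set $\xi_0\setminus I$ misses at most $2D$ points of $[0,L_k)$, so it contains a point $x_0\in[0,L_k)$ with $|x_0-z|\le L_k+2D$. Consider two paths that wait at $x_0$, for $0$ and for $D$ steps respectively, then move to $z$ at unit speed and stay there. Both reach $z$ by step $n$, and they are in $I$ during disjoint sets of steps. So one of them meets no fault, which implies $z\in\xi_n$. Thus the three $(k+1)$-blocks are good in $\xi_n$, a contradiction.

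A fault at step $i$ bounds the $i$-th factor in \eqref{eq:histories} by $\varepsilon_k$. Two faults at step $i$ with $|x-x'|\ge D$ bound it by
$$\|G_{k,x}G_{k,x'}\,\Phi_s(B_{k,x}B_{k,x'})\,G_{k,x}G_{k,x'}\| .$$
Let $r=(D-4)\ell_k/2$, and let $\Lambda$ be the union of the $r$-neighborhoods of the supports of $B_{k,x}$ and $B_{k,x'}$. These neighborhoods are at distance at least $\ell_k$, so $\Phi_s^\Lambda$ factorizes. As $\Omega s\le160\ell_k$, three applications of \eqref{eq:LR} bound the last display by $\varepsilon_k^2+Ce^{-\ell_k/2}$.

All the other factors are at most $1$, and there are at most $d^{\,n+1}$ sequences. Therefore
$$\varepsilon_{k+1}\le e^{CL^2(k+1)^4}\big(\varepsilon_k^2+e^{-\ell_k/2}\big).$$
Let $\beta_k=\min(-\log\varepsilon_k,\ell_k/4)$. Then $\beta_{k+1}\ge2\beta_k-CL^2(k+1)^4$, and so $\beta_k\ge2^k(\beta_0-CL^2)$. By Lemma \ref{lem:base}, $\beta_0\to\infty$ as $\Omega\to\infty$.
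\end{proof}

\subsection{Proof of the main theorem}
\label{subsec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textit{The absorbing phase.} We have
$$\L n_k=\Omega\,\Pi_kY_k-n_k\le\Omega(n_{k-1}+n_{k+1})-n_k .$$
By comparison with the corresponding linear system, both $\sup_k\omega_t(n_k)$ and $\sum_k\omega_t(n_k)$ are at most $e^{-(1-2\Omega)t}$ times their initial values. This proves the first assertion.

\medskip
\textit{Proof of (i).} Let $G$ and $G'$ be projections, and let $A'=\Phi_t(1-G')$, so that $0\le A'\le1$. For any state $\omega$, the triangle inequality for the seminorm $A\mapsto\omega(A^*A'A)^{1/2}$ gives
\begin{equation}\label{eq:triangle}
\omega_t(1-G')^{1/2}\le\omega(1-G)^{1/2}+\|G\,\Phi_t(1-G')\,G\|^{1/2}.
\end{equation}
Apply this with $t=T_k$, $G=\prod_{|x|\le i}G_{k,x}$ and $G'=\prod_{|x|\le i+1}G_{k,x}$, for $i=0,\dots,L_k-1$. Since $1-G'\le\sum_{|x|\le i}B_{k,x}$, the last term is at most $(2L_k\varepsilon_k)^{1/2}$. After these $L_k$ steps, $G'\le G_{k+1,0}$. So, with $t_k=\sum_{i<k}L_iT_i$,
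\begin{equation}\label{eq:growth}
\omega_{t_k}(1-G_{k,0})^{1/2}\le\omega(1-G_{0,0})^{1/2}+\sum_{i\ge0}L_i(2L_i\varepsilon_i)^{1/2}.
\end{equation}
Take $L=10D$. By Proposition \ref{prop:renorm}, the series is at most $1/4$ for all large $\Omega$. A good block contains an excited site. So it is enough to find a time $t$, a constant $c>0$ and a state $\omega'$ such that
\begin{equation}\label{eq:minor}
\omega^\xi_t\ge c\,\omega',\qquad\omega'(1-G_{0,0})\le1/16 .
\end{equation}
Indeed \eqref{eq:growth} then gives $1-e_{t+t_k}(\xi)\ge3c/4$ for every $k$.

By translation invariance assume that $\max\xi=-1$. Let $F$ consist of the site $N+1$ and the odd sites of $[0,N]$. Write $\L=\L_0+\sum_{k\in F}\mathcal J_k$, where $\mathcal J_kA=\sigma_k^+A\sigma_k^-$. The semigroup $e^{s\L_0}$ is completely positive, so all terms of the Dyson expansion of $\Phi_t$ in the $\mathcal J_k$ are positive maps.

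The functional $\omega^\xi\circ\L_0^n$ is a finite combination of matrix elements between finite configurations. Each application of $\L_0$ moves the right-most excited site by at most one step to the right, in only one of the two configurations. To excite site $N+1$ in both of them takes $2N+4$ applications, and the only way to do so is to excite $0,1,\dots,N+1$ in this order. Hence, for local $A$ and $s\to0$,
$$\omega^\xi\Big(e^{s\L_0}\prod_{k\in F}\mathcal J_k\,A\Big)=c's^{2N+4}\big(\omega^{\xi'}(A)+O(s)\big),$$
where $c'>0$ and $\xi'$ is the union of $\xi$ with the even sites of $[0,N]$. Note that $\omega^{\xi'}(G_{0,0})=1$.

Fix $s$ so small that the left-hand side is positive for $A=1$, and that its value at $A=1-G_{0,0}$ is less than $1/16$ of its value at $A=1$. Take $t$ slightly larger than $s$, and keep the part of the Dyson expansion in which each site of $F$ decays exactly once, during $[s,t]$. By continuity in the decay times, this part satisfies \eqref{eq:minor}.

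\medskip
\textit{Proof of (ii).} Let $\omega$ be the even mixture of the two alternating configurations. It is translation invariant, and all of its blocks are good at every scale. So $\omega_t(G_{k,0})\ge1-\varepsilon_k$ for $t\in[T_k,2T_k]$. In a good $k$-block the proportion of good $0$-blocks is at least $\prod_i(1-D/L_i)\ge1-2D/L$. By translation invariance,
$$\omega_t(G_{0,0})\ge(1-\varepsilon_k)(1-2D/L),\qquad T_k\le t\le2T_k .$$
Let $\nu$ be a weak-$*$ limit point of the states $T_k^{-1}\int_{T_k}^{2T_k}\omega_t\,dt$. It is stationary and translation invariant. For large $\Omega$, Proposition \ref{prop:renorm} gives $\nu(G_{0,0})\ge1-2D/L>0$, and therefore $\nu(n_0)>0$.

\medskip
\textit{Proof of (iii).} In the construction above we may let $L$ tend to infinity slowly with $\Omega$. We obtain stationary states $\nu_\Omega$ with $\nu_\Omega(G_{0,0})\to1$. Take any sequence $\Omega\to\infty$, and pass to a subsequence along which the moments of the $Q^\eta(\varphi)$ under $\nu_\Omega$ converge. They define a law $P$ on $\K$.

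Apply Proposition \ref{prop:limit} to these states, for any $T$. By stationarity $\Gamma(t)$ has law $P$ for every $t$, and $\int_0^1m(0,\cdot)\le1/2$ almost surely. Since $T$ is arbitrary, Proposition \ref{prop:spread} shows that $P$-almost surely $\Gamma=0$ on $[-2,2]$. By Proposition \ref{prop:noorder}, $\omega_{t,x}=\tr$ for almost every $(t,x)$ with $|x|<2$.

Now take $\varphi$ supported in $(-2,2)$ with $\int\varphi=1$. As $\nu_\Omega$ is stationary and translation invariant, Proposition \ref{prop:limit}(ii) gives $\nu_\Omega(A)\to\tr(A)$ for every local $A$, along a further subsequence. The initial sequence was arbitrary and the local observables are dense, so (iii) follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{agp} P. Aliferis, D. Gottesman and J. Preskill, Quantum accuracy threshold for concatenated distance-3 codes, \textit{Quantum Inf. Comput.} 6 (2006), 97--165.

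\bibitem{at} L. Ambrosio and D. Trevisan, Well-posedness of Lagrangian flows and continuity equations in metric measure spaces, \textit{Anal. PDE} 7 (2014), 1179--1234.

\bibitem{bk} T. Barthel and M. Kliesch, Quasi-locality and efficient simulation of Markovian quantum dynamics, \textit{Phys. Rev. Lett.} 108 (2012), 230504.

\bibitem{bohm} J. Bohm, R. Schmidt, M. Fleischhauer and D. Brady, Quantum contact processes on a topological lattice, arXiv:2604.03184.

\bibitem{br} O. Bratteli and D. W. Robinson, \textit{Operator Algebras and Quantum Statistical Mechanics 1}, 2nd edition, Springer, 1987.

\bibitem{carollo} F. Carollo, E. Gillman, H. Weimer and I. Lesanovsky, Critical behavior of the quantum contact process in one dimension, \textit{Phys. Rev. Lett.} 123 (2019), 100604.

\bibitem{cho} M. Cho, C. O. Nancarrow, P. Tadi\'c and Y. Xin, Bootstrapping open quantum many-body systems with absorbing phase transitions, arXiv:2604.19862.

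\bibitem{cordoba} A. C\'ordoba and D. C\'ordoba, A maximum principle applied to quasi-geostrophic equations, \textit{Comm. Math. Phys.} 249 (2004), 511--528.

\bibitem{gacs} P. G\'acs, Reliable computation with cellular automata, \textit{J. Comput. System Sci.} 32 (1986), 15--78.

\bibitem{gillman} E. Gillman, F. Carollo and I. Lesanovsky, Numerical simulation of critical dissipative non-equilibrium quantum systems with an absorbing state, \textit{New J. Phys.} 21 (2019), 093064.

\bibitem{haag} R. Haag, R. V. Kadison and D. Kastler, Asymptotic orbits in a free Fermi gas, \textit{Comm. Math. Phys.} 33 (1973), 1--22.

\bibitem{harris} T. E. Harris, Contact interactions on a lattice, \textit{Ann. Probab.} 2 (1974), 969--988.

\bibitem{lanford} O. E. Lanford and D. W. Robinson, Approach to equilibrium of free quantum systems, \textit{Comm. Math. Phys.} 24 (1972), 193--210.

\bibitem{lange} F. Lange, Z. Lenar\v{c}i\v{c} and A. Rosch, Time-dependent generalized Gibbs ensembles in open quantum systems, \textit{Phys. Rev. B} 97 (2018), 165138.

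\bibitem{mbdl} M. Marcuzzi, M. Buchhold, S. Diehl and I. Lesanovsky, Absorbing state phase transition with competing quantum and classical fluctuations, \textit{Phys. Rev. Lett.} 116 (2016), 245701; arXiv:1601.07305.

\bibitem{nvz} B. Nachtergaele, A. Vershynina and V. A. Zagrebnov, Lieb--Robinson bounds and existence of the thermodynamic limit for a class of irreversible quantum dynamics, \textit{Contemp. Math.} 552 (2011), 161--175.

\bibitem{ostmann} M. Ostmann, M. Marcuzzi, J. P. Garrahan and I. Lesanovsky, Localization in spin chains with facilitation constraints and disordered interactions, \textit{Phys. Rev. A} 99 (2019), 060101.

\bibitem{tartar} L. Tartar, Compensated compactness and applications to partial differential equations, in \textit{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV}, Pitman, 1979, 136--212.

\bibitem{zamolodchikov} A. B. Zamolodchikov, Expectation value of composite field $T\bar T$ in two-dimensional quantum field theory, arXiv:hep-th/0401146.

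\end{thebibliography}

\end{document}
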